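\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\T{\mathbb{T}}
\newcommand\LL{\mathbb{L}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\cA{\mathcal{A}}
\newcommand\cX{\mathcal{X}}
\newcommand\eps{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\cok}{cok}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\renewcommand{\leq}{\leqslant}
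\renewcommand{\geq}{\geqslant}

\begin{document}

\title{The singularity probability is exponentially small in every integral basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B_1,\ldots,B_D$ be any basis of the lattice of symmetric $n\times n$ integer matrices, or of all $n\times n$ integer matrices, and let $\xi_1,\ldots,\xi_D$ be independent uniform signs. We prove that
\[ \PP\big(\det(\xi_1B_1+\cdots+\xi_DB_D)=0\big)\leq 2e^{-cn}, \]
where $c>0$ depends neither on $n$ nor on the basis. For the two standard bases these are the theorems of Campos, Jenssen, Michelen and Sahasrabudhe and of Kahn, Koml\'os and Szemer\'edi. More generally, a sum of independent random integer matrices has corank at least $k$ with probability at most $2e^{-ckn}$ whenever the summands satisfy a spanning condition modulo one fixed odd prime. No independence between entries, rows or columns is assumed.
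\end{abstract}

\maketitle

\section{Introduction}

Choose the entries of an $n\times n$ matrix independently and uniformly from $\{-1,1\}$. Two rows may coincide, so the matrix is singular with probability at least $2^{-n}$ when $n\geq 2$. Koml\'os \cite{Komlos} showed that the singularity probability tends to zero, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} showed that it decays exponentially. Rudelson and Vershynin \cite{RV} later gave a geometric proof, Tikhomirov \cite{Tik} found the rate $(1/2+o(1))^n$, and a recent preprint of Hu, Song and Wu \cite{HSW} obtains the conjectured asymptotic.

For symmetric sign matrices, the dependence between each entry and its transpose was enough to delay these results by decades. Costello, Tao and Vu \cite{CTV} proved that the singularity probability tends to zero. After a series of improvements, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS}, whose paper is our starting point, proved that it is at most $e^{-cn}$. The sharp exponential rate has since been announced \cite{OAI}. Liang, Yu and Yu \cite{LYY} have shown that corank $k$ has probability at most $2e^{-ckn}$ whenever the entries above the diagonal are independent and have atoms bounded away from $1$. For non-symmetric sign matrices this corank bound is due to Hunter, Kwan, Sauermann and Sawhney \cite{HKSS}.

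The difficulty of the symmetric case raises a more basic question: how much independence does an exponential bound require? The proofs above all use that the randomness is aligned with the rows and columns, so that part of the matrix can be revealed while the rest stays random. Exponential bounds are also known for particular dependent models, such as dense regular graphs \cite{SWYY}, but these too have a rich row and column structure.

We show that, for integer matrices, no such structure is needed. Throughout, $\LL$ denotes either the lattice $\Sym_n(\Z)$ of symmetric integer matrices or the lattice $\Mat_n(\Z)$ of all integer matrices, and $D$ denotes its rank.

\begin{theorem}\label{thm:main}
Let $B_1,\ldots,B_D$ be any basis of $\LL$, let $B_0\in\LL$, and let $\xi_1,\ldots,\xi_D\in\{-1,1\}$ be independent and uniform. Then
\[ \PP\big(\det(B_0+\xi_1B_1+\cdots+\xi_DB_D)=0\big)\leq 2e^{-cn}, \]
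where $c>0$ is an absolute constant.
\end{theorem}

There is no restriction on the ranks of the $B_i$ or on the sizes of their entries. Thus the determinant, as a polynomial in the coefficients, may have degree $n$ in each of them, and a single row of the matrix may determine all the others.

\subsection{Sums of independent matrices}

Theorem~\ref{thm:main} follows from a result about arbitrary independent summands. Fix an odd prime $p$ and $\alpha\in(0,1]$. Let $X_1,\ldots,X_m$ be independent random elements of $\LL$, and let $X_i'$ be an independent copy of $X_i$. We call the family \emph{$\alpha$-spanning modulo $p$} if
\begin{equation}\label{eq:span}
\sum_{i=1}^m\PP\big((X_i-X_i')\bmod p\notin U\big)\geq\alpha\cdot\codim U
\end{equation}
for every subspace $U$ of the $\F_p$-vector space $\LL/p\LL$.

\begin{theorem}\label{thm:corank}
Let $X_1,\ldots,X_m$ be $\alpha$-spanning modulo $p$, and let $M=X_1+\cdots+X_m$. Then, for all $1\leq k\leq n$,
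\[ \PP\big(\rk(M)\leq n-k\big)\leq 2e^{-ckn}, \]
where the rank is over $\mathbb{Q}$ and $c>0$ depends only on $\alpha$ and $p$.
\end{theorem}

The order of the exponent cannot be improved, since a uniform $\{0,1\}$-matrix has $k$ zero columns with probability at least $2^{-kn}$. Condition \eqref{eq:span} makes no reference to the matrix structure of $\LL$, and it says nothing about how the residues modulo $p$ are lifted to integers. It holds in each of the following situations.
\begin{enumerate}
\item $M=B_0+\sum_i\xi_iB_i$, where the $B_i$ with $i\geq1$ span $\LL$ modulo $p$, and the $\xi_i$ are independent integers taking each residue modulo $p$ with probability at most $1-\alpha$.
\item The entries of $M$ (on and above the diagonal, in the symmetric case) are divided in any way into independent groups of size at most $b$, and within a group each non-trivial linear combination modulo $p$ takes each value with probability at most $1-\eps$. Here $\alpha=\eps/b$.
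\item $M$ is a random walk in $\LL$ with at least $\alpha n^2/\eps$ steps, whose step distribution gives mass at most $1-\eps$ to each affine hyperplane modulo $p$.
\end{enumerate}

Theorem~\ref{thm:corank} can be read as a Littlewood--Offord theorem for determinantal varieties. Hypotheses like \eqref{eq:span} go back to Hal\'asz \cite{Halasz}, and the probability that a random signed sum lies on a variety has been studied by Fox, Kwan and Spink \cite{FKS} and by Grebennikov and Kwan \cite{GK}. Those results give polynomial decay in the number of summands when the dimension is fixed. In Theorem~\ref{thm:main} the number of summands equals the dimension.

Our proof computes moments of the cokernel for exponentially large groups. Let $\T:=\Z[1/p]/\Z$. For a finite subgroup $V\leq\T^n$, let $\Gamma_V\supseteq\Z^n$ be its preimage in $\Z[1/p]^n$. Put $\sigma=0$ if $\LL=\Mat_n(\Z)$ and $\sigma=1$ if $\LL=\Sym_n(\Z)$. We say that $A\in\LL$ \emph{kills} $V$ if
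\[ Ax\in\Z^n\ \text{ for all }x\in\Gamma_V\quad(\sigma=0),\qquad\quad y^TAx\in\Z\ \text{ for all }x,y\in\Gamma_V\quad(\sigma=1). \]
For a finite abelian $p$-group $H$, let $I_H(A)$ be the number of injective homomorphisms $H\to\T^n$ whose image is killed by $A$.

\begin{theorem}\label{thm:moments}
Let $M$ be as in Theorem~\ref{thm:corank}. There is $c=c(\alpha,p)>0$ such that, if $n$ is large in terms of $\alpha$ and $p$, every abelian $p$-group $H$ with $|H|\leq e^{cn}$ satisfies
\[ \big|\,|H|^\sigma\,\EE\, I_H(M)-1\,\big|\leq e^{-cn}. \]
\end{theorem}

When $\sigma=0$, duality shows that $I_H(M)$ is the number of surjections from $\cok M=\Z^n/M\Z^n$ onto $H$. Wood \cite[Section~3]{WoodCL} showed that if all these moments tend to $1$ then
\[ \PP\big(\cok(M)\otimes\Z_p\cong G\big)\to|\Aut G|^{-1}\prod_{i\geq1}(1-p^{-i}) \]
for each finite abelian $p$-group $G$. So this Cohen--Lenstra law holds for every $\alpha$-spanning sum in $\Mat_n(\Z)$. For cokernels of matrices with independent entries see \cite{WoodCL,WoodSand,NW}, and for dependence within columns see Rajagopal \cite{Raj}.

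These results have two limitations. We do not obtain sharp constants in the exponent. We also need integer entries and a fixed prime, so our theorems do not include the real-valued results of \cite{LYY}. It seems plausible that Theorem~\ref{thm:main} holds for every basis of the corresponding space of complex matrices, but we do not prove this.

\subsection{Proof sketch and an induction on $p$-groups}

A singular matrix kills a cyclic group of every $p$-power order. So, by Markov's inequality, it is enough to bound $\EE I_H(M)$ for one cyclic group $H$ of order about $e^{cn}$. As in Wood's work \cite{WoodCL,WoodSand}, we expand this moment in characters. As in \cite{Halasz,KKS,CJMS}, we then replace $M$ by a lazier matrix whose Fourier transform is positive. Ours is a continuous-time random walk $Y_\lambda$, with Fourier transform $e^{-\lambda N(\Theta)}$. The non-zero frequencies $\Theta$ are sorted according to a subgroup $G\leq H$, and we must show that their total weight $u_G(\lambda)$ is small.

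Suppose that $G$ has rank $r$. Frequencies with $N(\Theta)\gtrsim rn$ lose a factor $C^{r}$ when $\lambda$ increases by $O(1/n)$. For the remaining, small, frequencies one would normally appeal to an inverse Littlewood--Offord theorem. Instead we multiply them by $p^2$. This produces fairly small frequencies attached to the smaller group $pG$, and a zero-pattern argument shows that the map has small fibres, whatever the basis. Hence $u_G$ decays at a rate proportional to $rn$, provided that $pG$ is under control.

To use this decay we need an initial bound on $u_G$. We shorten one cyclic factor of $G$ to obtain $G^-$, and set $G^+=G^-\oplus\Z/p$. For every matrix $A$ we show that
\[ I_G(A)\leq p^2I_{G^+}(A)+p^{r+2}I_{G^-}(A). \]
If groups are ordered by $|G|\cdot|pG|$, then both $G^+$ and $G^-$ precede $G$. So each step of an induction costs a factor $p^{O(r)}$, which is recovered in time $O(1/n)$. In constant time we can therefore take $cn$ steps, and we reach groups of exponential order.

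The induction begins with the groups $(\Z/p)^r$. For these we need a crude estimate: modulo $p$, the corank of $Y_\lambda$ is $o(n)$ with very high probability. With independent entries this follows by exposing rows. For a general basis we deduce it from a container lemma for the values of a quadratic map.

\subsection{Remarks on the layout}

Section~\ref{sec:defs} sets up the Fourier expansion. Sections~\ref{sec:zero} and~\ref{sec:cont} contain the counting arguments, and only Lemmas~\ref{lem:fibre} and~\ref{lem:base} are used afterwards. Sections~\ref{sec:two} and~\ref{sec:ind} carry out the induction, and Section~\ref{sec:proof} deduces the three theorems.

\section{Central definitions}\label{sec:defs}

From now on, $G$ and $H$ denote finite abelian $p$-groups. The \emph{rank} $r(G)$ is the least number of generators of $G$, so that $|G|=p^{r(G)}|pG|$. Rank does not increase on passing to a subgroup. We write $e(x)=e^{2\pi ix}$.

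A \emph{frequency} is an $n\times n$ matrix $\Theta$ with entries in $\T$, required to be symmetric if $\sigma=1$. For $A\in\LL$ put $\la\Theta,A\ra:=\sum_{i,j}\Theta_{ij}A_{ij}\in\T$. Let $R(\Theta)\leq\T^n$ be the group generated by the rows of $\Theta$, and let $r(\Theta)$ be its rank. Note that $r(\Theta-\Theta')\leq r(\Theta)+r(\Theta')$.

For a finite subgroup $V\leq\T^n$, let $\Lambda_V:=\{a\in\Z^n: a\cdot v=0\text{ for all }v\in V\}$. Define $\cA(V)$ to be the set of frequencies such that
\[ \Theta a=0\ \text{ for all }a\in\Lambda_V\quad(\sigma=0),\qquad\quad b^T\Theta a=0\ \text{ for all }a,b\in\Lambda_V\quad(\sigma=1). \]

\begin{fact}\label{fact:fourier}
Let $V\leq\T^n$ be finite. For every $A\in\LL$,
\begin{equation}\label{eq:kill}
\mathbf{1}[A\text{ kills }V]=|V|^{-n-\sigma}\sum_{\Theta\in\cA(V)}e(\la\Theta,A\ra).
\end{equation}
Moreover, every $\Theta\in\cA(V)$ satisfies
\begin{equation}\label{eq:three}
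r(\Theta)\leq2r(V),\qquad p^2\Theta\in\cA(pV),\qquad\Theta\in\cA(V\cap R(\Theta)).
\end{equation}
\end{fact}

\begin{proof}
Choose $g\in GL_n(\Z)$ with $\Gamma_V=g\big(\bigoplus_id_i^{-1}\Z\big)$, where the $d_i$ are powers of $p$ and $d_i=1$ for $i>r(V)$. The substitutions $A\mapsto g^TAg$ and $\Theta\mapsto g^{-1}\Theta g^{-T}$ preserve the pairing and the rank of $\Theta$, so we may assume that $g$ is the identity.

Put $d_{ij}=d_i^{\sigma}d_j$. Then $A$ kills $V$ exactly when $d_{ij}\mid A_{ij}$ for all $i,j$. These matrices form a subgroup of $\LL$ of index $|V|^{n+\sigma}$. Also $\Theta\in\cA(V)$ exactly when $d_{ij}\Theta_{ij}=0$ for all $i,j$. As $p$ is odd, $\cA(V)$ is the dual of the quotient, and \eqref{eq:kill} follows. The rows of $\Theta\in\cA(V)$ after the first $r(V)$ lie in $\T^{r(V)}\times\{0\}$, and so $r(\Theta)\leq2r(V)$.

The second part of \eqref{eq:three} holds because $p\Lambda_{pV}\subseteq\Lambda_V$. For the third, duality gives $\Lambda_{V\cap R(\Theta)}=\Lambda_V+\Lambda_{R(\Theta)}$, and $\Lambda_{R(\Theta)}=\{a:\Theta a=0\}$.
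\end{proof}

An \emph{$H$-pair} $(F,\Theta)$ consists of an injective homomorphism $F:H\to\T^n$ and a frequency $\Theta\in\cA(F(H))$. It is \emph{reduced} if $F(H)\subseteq R(\Theta)$. By \eqref{eq:kill}, any random $M\in\LL$ satisfies
\begin{equation}\label{eq:moment}
|H|^\sigma\,\EE I_H(M)=|H|^{-n}\sum_{H\text{-pairs }(F,\Theta)}\EE\, e(\la\Theta,M\ra).
\end{equation}

Until the end of Section~\ref{sec:ind}, we fix $B_1,\ldots,B_D\in\LL$ whose reductions form a basis of $\LL/p\LL$. Define
\[ N(\Theta):=\sum_{i=1}^D\sin^2\big(\pi\la\Theta,B_i\ra\big). \]
Since $|\sin(x+y)|\leq|\sin x|+|\sin y|$, the function $\sqrt N$ satisfies the triangle inequality. For $\lambda>0$ let $Y_\lambda:=\sum_i\zeta_iB_i$, where the $\zeta_i$ are independent and each is the difference of two independent Poisson variables of mean $\lambda/4$. Then $\EE\, e(x\zeta_i)=\exp(-\lambda\sin^2\pi x)$, and so $\EE\, e(\la\Theta,Y_\lambda\ra)=e^{-\lambda N(\Theta)}$. The quantities we study are
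\[ a_H(\lambda):=|H|^{-n}\sum_{H\text{-pairs}}e^{-\lambda N(\Theta)},\qquad u_H(\lambda):=|H|^{-n}\sum_{\text{reduced }H\text{-pairs}}e^{-\lambda N(\Theta)}, \]
together with the sum over non-trivial subgroups
\[ \Delta_H(\lambda):=\sum_{0\neq G\leq H}u_G(\lambda). \]
All three are non-increasing in $\lambda$, and $a_H(\lambda)=|H|^\sigma\EE I_H(Y_\lambda)$ by \eqref{eq:moment}. For the trivial group, $a_0(\lambda)=1$.

\begin{fact}\label{fact:reduce}
We have
\[ |H|^{-n}\sum_{H\text{-pairs},\ \Theta\neq0}e^{-\lambda N(\Theta)}\leq\Delta_H(\lambda). \]
In particular, $u_H(\lambda)\leq a_H(\lambda)\leq1+\Delta_H(\lambda)$.
\end{fact}

\begin{proof}
Given an $H$-pair $(F,\Theta)$ with $\Theta\neq0$, put $G=F^{-1}(R(\Theta))$. By \eqref{eq:three}, $(F|_G,\Theta)$ is a reduced $G$-pair, and $G\neq0$ because $\cA(0)=\{0\}$. A homomorphism $G\to\T^n$ has at most $|H/G|^n$ extensions to $H$, which gives the first inequality. The pairs with $\Theta=0$ number at most $|H|^n$.
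\end{proof}

\subsection{Constants}
No constant depends on $n$, on $\sigma$ or on the $B_i$. The constant $\gamma$ of Lemma~\ref{lem:fibre} depends only on $p$ and keeps its value throughout. When we take $n$ or $d$ to be large, this is in terms of $p$ and the fixed parameters of the statement being proved.

\section{Counting small frequencies I: zero-patterns}\label{sec:zero}

The aim of this section is to show that multiplication by $p^2$ has small fibres on the small frequencies of low rank.

\begin{lemma}\label{lem:fibre}
There is $\gamma=\gamma(p)>0$ with the following property. Let $r\geq1$ be an integer, let $t=\gamma rn$, and let $\Theta_0$ be a frequency. Then
\[ \big|\{\Theta:\ p^2\Theta=\Theta_0,\ r(\Theta)\leq2r,\ N(\Theta)\leq t\}\big|\leq e^{-p^4t}p^{rn/4}. \]
\end{lemma}

We use the linear algebra argument of R\'onyai, Babai and Ganapathy \cite{RBG}. Let $z_1,\ldots,z_D$ be polynomials of degree at most $2$ in $d$ variables over $\F_p$. For $x\in\F_p^d$ write $z(x)=(z_i(x))_i$ and $S(x)=\{i:z_i(x)\neq0\}$.

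\begin{fact}\label{fact:RBG}
Let $w\geq0$ be an integer and put $h=\binom{d+2w}{2w}$.
\begin{enumerate}
\item Every $\cX\subseteq\F_p^d$ has a subset $\cX_0$ of size at most $h$ with the following property: if $x\in\cX$ and $J\subseteq S(x)$ with $|J|\leq w$, then $J\subseteq S(x_0)$ for some $x_0\in\cX_0$.
\item At most $hp^w$ distinct vectors $z(x)$ have at most $w$ non-zero coordinates.
\end{enumerate}
\end{fact}

\begin{proof}
The polynomials of degree at most $2w$ form a space of dimension $h$. Choose at most $h$ points of $\cX$ whose evaluation functionals on this space span those of all points of $\cX$. If $\prod_{i\in J}z_i$ is non-zero at a point of $\cX$, then it is non-zero at a chosen point. This proves (1).

For $k\leq w$, apply (1) to $\cX=\{x:|S(x)|=k\}$ with $J=S(x)$. It shows that there are at most $h$ supports of size $k$. Part (2) follows, since $\sum_{k\leq w}(p-1)^k\leq p^w$.
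\end{proof}

The point is that neither bound involves the number $D$ of polynomials.

\begin{proof}[Proof of Lemma~\ref{lem:fibre}]
Let $b$ be the number of frequencies $\Psi$ with $p\Psi=0$, $r(\Psi)\leq4r$ and $N(\Psi)\leq4p^2t$. If $\Theta$ and $\Theta'$ belong to the set in the statement, then $p\Theta-p\Theta'$ is such a frequency. If in addition $p\Theta=p\Theta'$, then so is $\Theta-\Theta'$. The set therefore has size at most $b^2$.

Each such $\Psi$ equals $Z/p$ for some $Z\in\LL/p\LL$ of rank at most $4r$ over $\F_p$. Write $Z=UW^T$ with $U,W\in\F_p^{n\times4r}$. The coordinates $z_i=\tr(B_i^TUW^T)$ are quadratic polynomials in $d=8rn$ variables. They determine $Z$, because the $B_i$ form a basis modulo $p$ and the trace pairing on $\LL/p\LL$ is non-degenerate for odd $p$.

Each non-zero coordinate contributes at least $\sin^2(\pi/p)\geq4/p^2$ to $N(\Psi)$, so there are at most $w=\lfloor p^4t\rfloor$ of them. By Fact~\ref{fact:RBG}(2),
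\[ e^{p^4t}b^2\leq e^{p^4t}\binom{8rn+2w}{2w}^2p^{2w}. \]
Since $w\leq p^4\gamma rn$, the logarithm of the right-hand side is $O_p(\gamma\log(1/\gamma))\,rn$ for $\gamma\leq 1/2$. This is at most $(rn/4)\log p$ when $\gamma$ is small enough.
\end{proof}

\section{Counting small frequencies II: containers and the corank modulo $p$}\label{sec:cont}

Write $\cork_p(A)$ for the corank of $A$ modulo $p$. The following estimate starts our induction.

\begin{lemma}\label{lem:base}
For all $\lambda,\delta>0$ there is $\theta>0$ such that, for large $n$ and all integers $1\leq r\leq\theta n$,
\[ u_{(\Z/p)^r}(\lambda)\leq p^r\,\EE\, p^{\,r\cork_p(Y_\lambda)}\leq e^{\delta rn}. \]
\end{lemma}

Here we must count vectors $z(x)$ with up to $Kd$ non-zero coordinates, where $K$ is a large constant. In this range Fact~\ref{fact:RBG}(2) is too weak, and we need to lose only a factor $e^{o(d)}$.

\subsection{A container lemma for quadratic maps}

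We keep the notation of Fact~\ref{fact:RBG}. For $s\geq0$ define
\[ \Phi(s):=\max_{|C|\leq s}\ \max_{b\in\F_p^D}\ \big|\{x\in\F_p^d:z_i(x)=b_i\text{ for all }i\notin C\}\big|, \]
where $C$ ranges over subsets of $\{1,\ldots,D\}$.

\begin{lemma}\label{lem:container}
For all $K,\eps>0$ there is $K'=K'(K,\eps,p)$ such that, for large $d$ and any polynomials $z_1,\ldots,z_D$ of degree at most $2$,
\[ \big|\{x\in\F_p^d:|S(x)|\leq Kd\}\big|\leq e^{\eps d}\,\Phi(K'd). \]
\end{lemma}

The idea is that a small random sample from $S(x)$ determines a set of size $O(d)$ containing almost all of $S(x)$. This is in the spirit of the container method \cite{BMS,ST}, and the entropy step resembles the conditioning argument of Raghavendra and Tan \cite{RT}.

\begin{proof}
We may assume $\eps\leq1$. Put $w=\lceil\beta d\rceil$ and $h=\binom{d+2w}{2w}$, where $\beta=\beta(\eps,p)>0$ is so small that $h^2p^w\leq e^{\eps d/2}$ for large $d$. In particular $\log h\leq d$. Set $L=2K/\beta^2$ and $K'=Ke^L$.

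Fix $1\leq k\leq Kd$ such that $\cX=\{x:|S(x)|=k\}$ is non-empty. Choose $x\in\cX$ uniformly. Given $x$, choose $i_1,\ldots,i_{w+1}\in S(x)$ independently and uniformly, and put $\tau=(i_1,\ldots,i_w)$. By Fact~\ref{fact:RBG}(1), $\tau$ takes at most $hk^w$ values.

Write $\Ent$ for Shannon entropy. By exchangeability, $\Ent(i_{j+1}\mid i_1,\ldots,i_j)$ is non-increasing in $j$. The chain rule therefore gives
\begin{equation}\label{eq:ent}
\Ent(i_{w+1}\mid\tau)\leq\frac{\Ent(\tau)}w\leq\log k+\frac{\log h}w\leq\log k+\frac1\beta.
\end{equation}
Let $\pi_\tau(i)=\PP(i\in S(x)\mid\tau)$, so that $\PP(i_{w+1}=i\mid\tau)=\pi_\tau(i)/k$. Then \eqref{eq:ent} says that the non-negative random variable $\log(1/\pi_\tau(i_{w+1}))$ has mean at most $1/\beta$. Define
\[ C_\tau:=\{i:\pi_\tau(i)\geq e^{-L}\}. \]
Since $\sum_i\pi_\tau(i)=k$, we have $|C_\tau|\leq K'd$. By Markov's inequality,
\[ \EE\,|S(x)\setminus C_\tau|=k\,\PP(i_{w+1}\notin C_\tau)\leq\frac{Kd}{\beta L}\leq\frac w2. \]
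So $|S(x)\setminus C_\tau|\leq w$ with probability at least $1/2$.

Now fix a value of $\tau$ and apply Fact~\ref{fact:RBG}(2) to the polynomials $z_i$ with $i\notin C_\tau$. It shows that at most $hp^w\Phi(K'd)$ points $x$ satisfy $|S(x)\setminus C_\tau|\leq w$. Each outcome $(x,\tau)$ has probability at most $|\cX|^{-1}k^{-w}$, and so
\[ \frac12\leq hk^w\cdot hp^w\Phi(K'd)\cdot|\cX|^{-1}k^{-w}. \]
Thus $|\cX|\leq2e^{\eps d/2}\Phi(K'd)$. This bound is trivial for $k=0$. Summing over $k\leq Kd$ proves the lemma.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:base}}

We first record that a linear space of small codimension behaves well.

\begin{fact}\label{fact:subspace}
Let $\eps>0$ and let $n$ be large. If $A$ is uniform on a subspace of $\LL/p\LL$ of codimension at most $\eps^2n^2/8$, and $1\leq r\leq\eps n/8$, then $\EE\, p^{\,r\cork_p(A)}\leq2p^{\eps rn}$.
\end{fact}

\begin{proof}
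There are at most $4p^{j(n-j)}$ subspaces of $\F_p^n$ of dimension $j$. A uniform element of $\LL/p\LL$ vanishes on a given one with probability at most $p^{-jn+j(j-1)/2}$. So for $j>\eps n$,
\[ p^{rj}\,\PP(\cork_p(A)\geq j)\leq4p^{rj+\eps^2n^2/8-j^2/2}\leq4p^{-j^2/4}. \]
These terms sum to at most $1$, and the coranks up to $\eps n$ contribute at most $p^{\eps rn}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
If $A$ kills $V$ then $Av=0$ for all $v\in V$. Hence $I_{(\Z/p)^r}(A)\leq p^{r\cork_p(A)}$, which gives the first inequality.

For the second, let $x=(U,W)$ range over pairs of $n\times r$ matrices over $\F_p$. Put $d=2rn$ and $z_i(x)=\tr(W^TB_iU)$. For $A=\sum_ic_iB_i$, summing first over $W$ gives
\begin{equation}\label{eq:corksum}
\sum_xe\Big(\sum_ic_iz_i(x)/p\Big)=p^{rn}\,\big|\{U:AU=0\}\big|=p^{rn+r\cork_p(A)}.
\end{equation}
Take $A=Y_\lambda$ and set $K=p^2\log p/(4\lambda)$. A point with $|S(x)|>Kd$ has $e^{-4\lambda|S(x)|/p^2}\leq p^{-d}$, so
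\begin{equation}\label{eq:corkbound}
\EE\, p^{\,r\cork_p(Y_\lambda)}\leq p^{-rn}\sum_xe^{-4\lambda|S(x)|/p^2}\leq1+p^{-rn}e^{\delta d/8}\,\Phi(K'd),
\end{equation}
where $K'=K'(K,\delta/8,p)$ comes from Lemma~\ref{lem:container}.

To bound $\Phi(K'd)$, fix $C$ with $|C|\leq K'd$ and $b\in\F_p^D$. Let $c_i\in\F_p$, for $i\notin C$, be independent and uniform, and put $A=\sum_{i\notin C}c_iB_i$. By orthogonality and \eqref{eq:corksum},
\[ \big|\{x:z_i(x)=b_i\text{ for all }i\notin C\}\big|=\EE\sum_xe\Big(\sum_{i\notin C}c_i(z_i(x)-b_i)/p\Big)\leq p^{rn}\,\EE\, p^{\,r\cork_p(A)}. \]
The matrix $A$ is uniform on a subspace of codimension $|C|\leq2K'\theta n^2$. Put $\eps=\delta/(4\log p)$ and $\theta=\min\{\eps/8,\eps^2/(16K')\}$. Then Fact~\ref{fact:subspace} gives $\Phi(K'd)\leq2p^{rn}e^{\delta rn/4}$. So \eqref{eq:corkbound} is at most $3e^{\delta rn/2}$, which is at most $p^{-r}e^{\delta rn}$ for large $n$.
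\end{proof}

\section{Induction on $p$-groups I: two inequalities}\label{sec:two}

This section provides the two moves of the induction. The first says that $u_G$ decays at a rate proportional to $r(G)n$.

\begin{lemma}\label{lem:decay}
Let $G$ have rank $r$, where $1\leq r\leq n/8$. For $\lambda\in(0,1]$ and $\eta\geq0$,
\[ u_G(\lambda+\eta)\leq e^{-\gamma\eta rn}u_G(\lambda)+p^{-rn/2}a_{pG}(\lambda). \]
\end{lemma}

For the second, suppose that $pG\neq0$. Write $G=G_0\oplus\la g\ra$, where $g$ has order at least $p^2$, and define
\[ G^-:=G_0\oplus\la pg\ra,\qquad G^+:=G^-\oplus\Z/p. \]

\begin{lemma}\label{lem:compare}
If $G$ has rank $r$ and $pG\neq0$, then for every $\lambda>0$,
\[ a_G(\lambda)\leq p^2a_{G^+}(\lambda)+p^{r+3}a_{G^-}(\lambda). \]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Put $t=\gamma rn$. The reduced $G$-pairs with $N(\Theta)>t$ contribute at most $e^{-\eta t}u_G(\lambda)$ to $u_G(\lambda+\eta)$. On the remaining reduced pairs consider the map
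\[ (F,\Theta)\mapsto(F|_{pG},\,p^2\Theta). \]
By \eqref{eq:three}, each image is a $pG$-pair, and its frequency satisfies $N(p^2\Theta)\leq p^4t$. Since $\lambda\leq1$, the number of images is at most $e^{p^4t}|pG|^na_{pG}(\lambda)$.

Fix an image. As $r(\Theta)\leq2r$, Lemma~\ref{lem:fibre} leaves at most $e^{-p^4t}p^{rn/4}$ choices for $\Theta$. Fix $\Theta$ as well. Because the pairs are reduced, any two choices of $F$ differ by a homomorphism $G/pG\to R(\Theta)$. There are at most $p^{2r^2}\leq p^{rn/4}$ of these. The remaining pairs therefore contribute at most
\[ |G|^{-n}\cdot p^{rn/2}\cdot|pG|^na_{pG}(\lambda)=p^{-rn/2}a_{pG}(\lambda). \qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Since $|G|=|G^+|=p|G^-|$, it is enough to show that every $A\in\LL$ satisfies
\begin{equation}\label{eq:pointwise}
I_G(A)\leq p^2I_{G^+}(A)+p^{r+2}I_{G^-}(A).
\end{equation}
Call a homomorphism into $\T^n$ \emph{good} if it is injective and $A$ kills its image. Restrictions of good homomorphisms are good. Fix a good $F:G^-\to\T^n$, with image $V$.

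For $z\in\T^n$ let $\tilde z\in\Z[1/p]^n$ denote a lift. Let $E$ be the $\F_p$-vector space of all $z\in\T^n$ such that $pz=0$, $Az=0$ and, if $\sigma=1$, also $y^TA\tilde z\in\Z$ for all $y\in\Gamma_V$. The last condition does not depend on the lift, because $A$ kills $V$. A good extension of $F$ to $G$ is determined by its value at $g$, and any two such values differ by an element of $E$. So there are at most $|E|$ good extensions to $G$.

If $\sigma=1$, then $q(z):=p\,\tilde z^TA\tilde z\bmod p$ is a well-defined quadratic form on $E$, since $p\tilde z$ and $A\tilde z$ are integer vectors. If $\sigma=0$, put $q=0$. By Warning's theorem \cite{Warning}, a quadratic form on $\F_p^j$ has at least $p^{j-2}$ zeros. Thus $q$ has at least $|E|/p^2$ zeros, and at most $p^r$ of them lie in $V$.

If $z\in E\setminus V$ is a zero of $q$, then $A$ kills $V\oplus\la z\ra$, so $z$ defines a good extension of $F$ to $G^+$. Hence
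\[ |E|\leq p^2\big(\,|\{\text{good extensions of $F$ to }G^+\}|+p^r\big). \]
Summing over $F$ proves \eqref{eq:pointwise}.
\end{proof}

\section{Induction on $p$-groups II: reaching exponential order}\label{sec:ind}

We now combine Lemmas~\ref{lem:base}, \ref{lem:decay} and \ref{lem:compare} to obtain our main estimate.

\begin{theorem}\label{thm:Delta}
For every $\lambda\in(0,1]$ there is $c_1=c_1(\lambda,p)\in(0,1/2)$ such that, for large $n$, every $H$ with $|H|\leq p^{c_1n}$ satisfies $\Delta_H(\lambda)\leq p^{-c_1n}$.
\end{theorem}

We need a bound on the number of subgroups that does not depend on the size of $H$.

\begin{fact}\label{fact:subgroups}
For $r\geq1$ and $d\geq0$, the group $H$ has at most $p^{2r(d+1)}$ subgroups of rank $r$ and index $p^d$.
\end{fact}

\begin{proof}
Let $H\cong\bigoplus_i\Z/p^{h_i}$, and let $G\cong\bigoplus_{i\leq r}\Z/p^{g_i}$ be such a subgroup, with both sequences non-increasing. Then $h_i-d\leq g_i\leq h_i$ for $i\leq r$. So there are at most $(d+1)^r\leq2^{rd}$ possible isomorphism types.

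The number of subgroups isomorphic to a given such $G$ is at most
\[ \frac{|\Hom(G,H)|}{|\Aut G|}\leq\frac{|\End G|\cdot|\Hom(G,H/G)|}{|\Aut G|}\leq2^rp^{rd}. \]
Here we used $|\Aut G|\geq(1-1/p)^r|\End G|$. This holds because $\End G$ modulo its radical is a product of matrix rings over $\F_p$ whose sizes sum to $r$. Multiplying the two bounds proves the fact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Delta}]
Put $\delta=\gamma\lambda/8$, and let $\theta$ be given by Lemma~\ref{lem:base} for the parameters $\lambda/4$ and $\delta$. Set $Q=p^5$ and $\eta=\log(2Q^2)/(\gamma n)$. Choose $\kappa=\kappa(\lambda,p)>0$ so small that, for large $n$, the integer $J=\lfloor\kappa n\rfloor$ satisfies
\begin{equation}\label{eq:params}
J\leq\min\{\theta,1/8\}\,n,\qquad J\eta\leq\lambda/2,\qquad4Q^{J+1}\leq\min\{e^{\delta n},p^{n/2}\}.
\end{equation}
Let $\lambda_j=\lambda/2+j\eta$, so that $\lambda_j\leq\lambda$ for $j\leq J$. Define the \emph{size} of a group by
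\[ s(G):=\log_p|G|+\log_p|pG|. \]
Then $r(G)\leq s(G)$, and a subgroup of index $p^d$ in $H$ has size at most $s(H)-d$. Moreover $s(G^+)=s(G)-1$ and $s(G^-)=s(G)-2$.

\begin{claim}\label{claim}
For each $0\leq j\leq J$ we have
\begin{align}
u_G(\lambda_j)&\leq Q^{-r(G)(j-s(G)+1)}&&\text{whenever }G\neq0\text{ and }s(G)\leq j,\label{eq:IH}\\
\Delta_H(\lambda_j)&\leq Q^{-(j-s(H))}&&\text{whenever }s(H)\leq j.\label{eq:IH2}
\end{align}
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim}]
For a given $j$, \eqref{eq:IH} implies \eqref{eq:IH2}. Indeed, by Fact~\ref{fact:subgroups},
\[ \Delta_H(\lambda_j)\leq\sum_{r\geq1}\sum_{d\geq0}p^{2r(d+1)}Q^{-r(j-s(H)+d+1)}\leq Q^{-(j-s(H))}\sum_{r\geq1}\sum_{d\geq0}p^{-3r(d+1)}, \]
and the last sum is less than $1$.

For $j=0$, \eqref{eq:IH} is vacuous. Suppose the claim holds for some $j<J$. By Fact~\ref{fact:reduce},
\begin{equation}\label{eq:two}
a_H(\lambda_j)\leq2\qquad\text{whenever }s(H)\leq j.
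\end{equation}
Let $G\neq0$ have size $s\leq j+1$ and rank $r$. Then $r\leq J$, so Lemmas~\ref{lem:base} and~\ref{lem:decay} are available. We must show that $u_G(\lambda_{j+1})\leq Q^{-r(j+2-s)}$.

Suppose first that $pG=0$. We apply Lemma~\ref{lem:decay} between the times $\lambda/4$ and $\lambda/2$, followed by Lemma~\ref{lem:base} and \eqref{eq:params}. This gives
\[ u_G(\lambda_{j+1})\leq u_G(\lambda/2)\leq e^{-2\delta rn}e^{\delta rn}+p^{-rn/2}\leq Q^{-r(J+1)}, \]
which is enough.

Now suppose that $pG\neq0$. We first check that
\begin{equation}\label{eq:entry}
u_G(\lambda_j)\leq Q^{-r(j-s)}.
\end{equation}
If $s\leq j$, this follows from \eqref{eq:IH}. If $s=j+1$, then \eqref{eq:two} applies to both $G^+$ and $G^-$, and Lemma~\ref{lem:compare} gives
\[ u_G(\lambda_j)\leq a_G(\lambda_j)\leq2p^2+2p^{r+3}\leq p^{r+4}\leq Q^r. \]
So \eqref{eq:entry} holds. Since $s(pG)\leq j$, we may combine Lemma~\ref{lem:decay} with \eqref{eq:two} and \eqref{eq:entry} to obtain
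\[ u_G(\lambda_{j+1})\leq(2Q^2)^{-r}Q^{-r(j-s)}+2p^{-rn/2}\leq\tfrac12Q^{-r(j+2-s)}+\tfrac12Q^{-r(J+1)}. \]
This is at most $Q^{-r(j+2-s)}$, as required.
\end{proof}

Finally, let $c_1=\kappa/5$. If $|H|\leq p^{c_1n}$ and $n$ is large, then $s(H)\leq2c_1n\leq J/2$. By \eqref{eq:IH2}, we have $\Delta_H(\lambda)\leq\Delta_H(\lambda_J)\leq Q^{-J/2}\leq p^{-c_1n}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to compare an $\alpha$-spanning sum with the walks $Y_\lambda$, and then to pass from moments to the rank.

\subsection{Extracting bases}

We use Edmonds' base packing theorem \cite{Edmonds}. For vector spaces it states the following: if a finite multiset of vectors has at least $\ell\cdot\codim U$ members outside each subspace $U$, then it contains $\ell$ disjoint bases.

\begin{lemma}\label{lem:dominate}
Let $M$ be as in Theorem~\ref{thm:corank}. There are finitely many $D$-tuples in $\LL$, each a basis modulo $p$, whose associated functions $N_1,\ldots,N_\ell$ satisfy
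\[ |\EE\, e(\la\Theta,M\ra)|\leq\frac1\ell\sum_{j=1}^\ell e^{-\alpha N_j(\Theta)/4} \]
for every frequency $\Theta$.
\end{lemma}

\begin{proof}
For $B\in\LL$ put $\omega(B)=\sum_i\PP(X_i-X_i'=B)$. We have
\[ |\EE\, e(\la\Theta,X_i\ra)|^2=1-2\,\EE\sin^2(\pi\la\Theta,X_i-X_i'\ra). \]
So independence and the inequality $1-x\leq e^{-x}$ give
\begin{equation}\label{eq:levy}
|\EE\, e(\la\Theta,M\ra)|\leq\exp\Big(-\sum_B\omega(B)\sin^2(\pi\la\Theta,B\ra)\Big).
\end{equation}

Choose a finite subset $\mathcal{B}$ of the support of $\omega$ that omits total weight at most $\alpha/2$. By \eqref{eq:span}, for every subspace $U$, the members of $\mathcal{B}$ lying outside $U$ modulo $p$ have total weight at least $(\alpha/2)\codim U$. Take $\ell$ so large that $2\ell\omega(B)/\alpha\geq1$ for all $B\in\mathcal{B}$. Form the multiset containing $\lceil2\ell\omega(B)/\alpha\rceil\leq4\ell\omega(B)/\alpha$ copies of each $B\in\mathcal{B}$. By Edmonds' theorem it contains $\ell$ disjoint bases modulo $p$. Hence
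\[ \sum_B\omega(B)\sin^2(\pi\la\Theta,B\ra)\geq\frac{\alpha}{4\ell}\sum_{j=1}^\ell N_j(\Theta). \]
The lemma follows from \eqref{eq:levy} and the convexity of the exponential function.
\end{proof}

\subsection{Moments, corank and singularity}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Let $c_1=c_1(\alpha/4,p)$ be as in Theorem~\ref{thm:Delta}, and suppose that $|H|\leq e^{c_1n}$. We use \eqref{eq:moment}.

The pairs with $\Theta=0$ contribute the probability that a uniformly random homomorphism $H\to\T^n$ is injective. A given non-zero element lies in its kernel with probability at most $p^{-n}$, so this contribution is between $1-|H|p^{-n}$ and $1$.

For the pairs with $\Theta\neq0$, apply Lemma~\ref{lem:dominate}, and then Fact~\ref{fact:reduce} and Theorem~\ref{thm:Delta} to each of the $\ell$ bases. Their total contribution is at most $p^{-c_1n}$ in absolute value. Since $p\geq3$ and $c_1<1/2$, we have $|H|p^{-n}+p^{-c_1n}\leq e^{-c_1n}$ for large $n$.
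\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corank}]
By decreasing the final constant, we may assume that $n$ is large. Let $c$ be as in Theorem~\ref{thm:moments}, let $q$ be the largest power of $p$ with $q\leq e^{cn}$, and let $H=\Z/q$. Then $\EE I_H(M)\leq2$.

Suppose that $\rk(M)\leq n-k$. Then $K=\{x\in\Z^n:Mx=0\}$ is a direct summand of $\Z^n$ of rank at least $k$. For each $x\in K\setminus pK$, the element $x/q\in\T^n$ has order $q$, and $M$ kills the group it generates. Vectors that are distinct modulo $qK$ give distinct elements, so $I_H(M)\geq q^k/2$. By Markov's inequality,
\[ \PP(\rk(M)\leq n-k)\leq4q^{-k}\leq4\big(pe^{-cn}\big)^k\leq e^{-ckn/2}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p=3$, and use the summands $B_0,\xi_1B_1,\ldots,\xi_DB_D$. For every subspace $U$ of $\LL/3\LL$, at least $\codim U$ of the matrices $B_1,\ldots,B_D$ lie outside $U$ modulo $3$. Also $\xi_i-\xi_i'$ is non-zero modulo $3$ with probability $1/2$. So \eqref{eq:span} holds with $\alpha=1/2$, and Theorem~\ref{thm:corank} with $k=1$ completes the proof.
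\end{proof}

\begin{thebibliography}{99}

\bibitem{BMS} J.~Balogh, R.~Morris and W.~Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.} 28 (2015), 669--709.

\bibitem{CJMS} M.~Campos, M.~Jenssen, M.~Michelen and J.~Sahasrabudhe. The singularity probability of a random symmetric matrix is exponentially small. \emph{J. Amer. Math. Soc.} 38 (2025), 179--224.

\bibitem{CTV} K.~Costello, T.~Tao and V.~Vu. Random symmetric matrices are almost surely nonsingular. \emph{Duke Math. J.} 135 (2006), 395--413.

\bibitem{Edmonds} J.~Edmonds. Lehman's switching game and a theorem of Tutte and Nash-Williams. \emph{J. Res. Nat. Bur. Standards} 69B (1965), 73--77.

\bibitem{FKS} J.~Fox, M.~Kwan and H.~Spink. Geometric and o-minimal Littlewood--Offord problems. arXiv:2106.04894.

\bibitem{GK} A.~Grebennikov and M.~Kwan. Geometric Littlewood--Offord problems via lattice point counting. arXiv:2505.24699.

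\bibitem{Halasz} G.~Hal\'asz. Estimates for the concentration function of combinatorial number theory and probability. \emph{Period. Math. Hungar.} 8 (1977), 197--211.

\bibitem{HSW} X.~Hu, Z.~Song and X.~Wu. Sharp singularity asymptotics for discrete random matrices. arXiv:2609.39463.

\bibitem{HKSS} Z.~Hunter, M.~Kwan, L.~Sauermann and M.~Sawhney. On random matrices with large corank. Preprint, 2025.

\bibitem{KKS} J.~Kahn, J.~Koml\'os and E.~Szemer\'edi. On the probability that a random $\pm1$-matrix is singular. \emph{J. Amer. Math. Soc.} 8 (1995), 223--240.

\bibitem{Komlos} J.~Koml\'os. On the determinant of $(0,1)$ matrices. \emph{Studia Sci. Math. Hungar.} 2 (1967), 7--21.

\bibitem{LYY} H.~Liang, K.~Yu and T.~Yu. Exponential singularity and rank bounds for random symmetric matrices. arXiv:2610.39424.

\bibitem{NW} H.~H.~Nguyen and M.~M.~Wood. Local and global universality of random matrix cokernels. arXiv:2210.08526.

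\bibitem{OAI} OpenAI. The sharp exponential rate of singularity for symmetric Bernoulli matrices. Preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{Proc. SODA} (2012), 373--387.

\bibitem{Raj} I.~Rajagopal. Universality for cokernels of partially random integral matrices. arXiv:2607.06952.

\bibitem{RBG} L.~R\'onyai, L.~Babai and M.~K.~Ganapathy. On the number of zero-patterns of a sequence of polynomials. \emph{J. Amer. Math. Soc.} 14 (2001), 717--735.

\bibitem{RV} M.~Rudelson and R.~Vershynin. The Littlewood--Offord problem and invertibility of random matrices. \emph{Adv. Math.} 218 (2008), 600--633.

\bibitem{ST} D.~Saxton and A.~Thomason. Hypergraph containers. \emph{Invent. Math.} 201 (2015), 925--992.

\bibitem{SWYY} Z.~Song, H.~Wang, S.~Yin and K.~Yu. The singularity probability of dense random regular graphs. arXiv:2610.09380.

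\bibitem{Tik} K.~Tikhomirov. Singularity of random Bernoulli matrices. \emph{Ann. of Math.} 191 (2020), 593--634.

\bibitem{Warning} E.~Warning. Bemerkung zur vorstehenden Arbeit von Herrn Chevalley. \emph{Abh. Math. Sem. Univ. Hamburg} 11 (1935), 76--83.

\bibitem{WoodSand} M.~M.~Wood. The distribution of sandpile groups of random graphs. \emph{J. Amer. Math. Soc.} 30 (2017), 915--958.

\bibitem{WoodCL} M.~M.~Wood. Random integral matrices and the Cohen--Lenstra heuristics. \emph{Amer. J. Math.} 141 (2019), 383--398.

\end{thebibliography}

\end{document}
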